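\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pM}{{\partial M}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\ub}{\underline b}
\newcommand{\uL}{\underline L}
\newcommand{\uz}{\underline\zeta}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}
\title[Interior uniqueness from disjoint data]{Interior uniqueness for the Lorentzian Calder\'on problem with data on disjoint sets}
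\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation on a Lorentzian manifold of dimension $n\ge3$ with strictly null-convex timelike boundary. Dirichlet sources act on an open set $U\subset\pM$, and Neumann data are recorded on a disjoint open set $V$. We prove that these measurements determine the metric, the magnetic potential and the scalar potential, up to gauge, in a full neighborhood in $M$ of any point of $U$ from which all light rays reach $V$. Uniqueness extends to every region of such points that is foliated from $U$ by strictly null-convex hypersurfaces. The same holds on the side of $V$. The coefficients are merely smooth, depend on time, and are not assumed to be known anywhere. In particular, transmission data between two opposite hemispheres determine a time-dependent potential in the whole Minkowski cylinder over a ball. The proof uses exponential solutions supported in two spacelike wedges.
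\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a time-oriented Lorentzian manifold of dimension $n\ge3$ and signature $(-,+,\dots,+)$, with timelike boundary. For a smooth real $1$-form $A$ and a smooth function $q$, set
\[
\Box_{g,A,q}=|\det g|^{-1/2}(\partial_j-iA_j)|\det g|^{1/2}g^{jk}(\partial_k-iA_k)+q .
\]
Fix disjoint open sets $U,V\subset\pM$. Given $f\in C_c^\infty(U)$, let $w$ be the solution of $\Box_{g,A,q}w=0$, $w|_{\pM}=f$, that vanishes in the distant past. The restricted Dirichlet-to-Neumann (DN) map is
\[
\Lambda^{U,V}_{g,A,q}f=\partial_\nu w|_V,
\]
where $\nu$ is the outer unit normal. We ask whether it determines $(g,A,q)$ in the interior of $M$.

When sources and receivers occupy the same set and the coefficients are independent of time, or analytic in time, the Boundary Control method gives uniqueness \cite{BK,Es}. It rests on Tataru's unique continuation theorem \cite{Ta}, which fails for smooth time dependence \cite{Al}. For smooth coefficients, Stefanov and Yang \cite{SY} recovered the boundary jets. Interior uniqueness in a fixed conformal class was proved by Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} under curvature bounds, and by Filippas and Oksanen \cite{FO} under a null-cone foliation condition. Oksanen, Rakesh and Salo \cite{ORS1,ORS2} compared two compactly supported perturbations of the Minkowski metric, one of which is small. These interior results use data on the whole boundary. See \cite{Ki} for potentials and partial data in the Minkowski metric, and \cite{OS} for counterexamples.

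Much less is known for disjoint sets. For time-independent metrics, Lassas and Oksanen proved uniqueness when the closures of the sets meet \cite{LO1}, and under exact controllability or a spectral condition \cite{LO2}. Kian, Kurylev, Lassas and Oksanen \cite{KKLO} recovered time-independent lower order terms near a strictly convex receiver set, for a known metric and under exact controllability. On closed manifolds, Ylinen \cite{Yl} found a sharp spectral threshold and showed that uniqueness fails without further hypotheses. Kian and Uhlmann \cite{KU} treated time-dependent coefficients for an equation with nonlocal attenuation.

The Lorentzian problem with disjoint data was introduced by Yi and Zhang \cite{YZ}, whose paper is our starting point. At points of $U$ and $V$ joined by gliding rays, they determined the jet of the conformal class of $g$, the induced metric up to a locally constant factor, and the tangential part of $A$. Their results concern the boundary. To our knowledge, no interior uniqueness theorem was available in this setting for smooth time-dependent coefficients, even with $g$ known. We prove one for all three coefficients.

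\subsection*{Main results}
We use the class of manifolds of \cite{YZ}, which goes back to \cite{HU}.

\begin{defn}
A connected Lorentzian manifold $(M,g)$ of dimension $n\geq 3$ with nonempty boundary is \emph{admissible} if there is a smooth proper surjection $t:M\to\R$ with $dt$ timelike, and $\pM$ is timelike and strictly null-convex. The last condition means that $g(\nabla_X\nu,X)>0$ for all null $X\in T\pM\setminus0$. We orient time by $t$.
\end{defn}

A \emph{light ray} is a null geodesic broken by reflections at $\pM$, or a null geodesic of $\pM$ (the projection of a gliding ray).

\begin{defn}
A point of $M$ is \emph{$V$-visible} if every future-directed light ray issuing from it meets $V$. It is \emph{$U$-visible} if every past-directed one meets $U$.
\end{defn}

This is the geometric control condition of \cite{BLR}, imposed only on the rays through one point.

\begin{defn}\label{def:gauge}
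The triples $(g_j,A_j,q_j)$, $j=1,2$, are \emph{gauge equivalent} on an open set $D\subset M$ if there are a diffeomorphism $\Phi$ of $D$ onto an open subset of $M$, and smooth functions $\varphi:D\to\R$ and $\omega:D\to\mathbb S^1\subset\mathbb C$, such that
\begin{equation}\label{eq:gauge}
\begin{gathered}
\Phi^*g_2=e^{2\varphi}g_1,\qquad \Phi^*A_2=A_1+i\omega^{-1}d\omega,\\
\Phi^*(q_2+c_n\Scal_{g_2})=e^{-2\varphi}(q_1+c_n\Scal_{g_1}),\qquad c_n=\tfrac{n-2}{4(n-1)},
\end{gathered}
\end{equation}
and such that, on $D\cap\pM$, we have $\Phi=\mathrm{id}$, $\omega=1$, and $\varphi$ is locally constant.
\end{defn}

These are the natural invariances of the problem. For the constant boundary values of $\varphi$, see \cite[\S2.4]{YZ}.

\begin{thm}\label{thm:local}
Let $(M,g_1)$ and $(M,g_2)$ be admissible, let $U,V\subset\pM$ be disjoint open sets, and suppose that
\begin{equation}\label{eq:data}
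\Lambda^{U,V}_{g_1,A_1,q_1}=\Lambda^{U,V}_{g_2,A_2,q_2}.
\end{equation}
Let $x_0$ be a $V$-visible point of $U$, or a $U$-visible point of $V$, with respect to $g_1$. Then the two triples are gauge equivalent in a neighborhood of $x_0$ in $M$.
\end{thm}

\begin{defn}
An open set $D\subset M$ is \emph{foliated from $U$} if $D\cap\pM\subset U$ and $D=\{\rho<0\}$, where $\rho\in C^\infty(M)$ has the following properties:
\begin{enumerate}
\item the sets $\{\rho\le s\}$, $s<0$, are compact;
\item in $D\setminus\pM$, the covector $d\rho$ is nonzero and spacelike, and $\Hess\rho(X,X)<0$ for every null $X\neq0$ with $d\rho(X)=0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:global}
Let $g_1,g_2,U,V$ be as in Theorem \ref{thm:local}, and assume \eqref{eq:data}. Suppose that, with respect to $g_1$, the set $D$ is foliated from $U$ and all its points are $V$-visible. Then the two triples are gauge equivalent on $D$. The same holds if $D$ is foliated from $V$ and all its points are $U$-visible.
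\end{thm}

The second metric is only assumed to be admissible. The sets $U$ and $V$ may be far apart, and the medium between them is unknown and may have conjugate points. Visibility is a stronger hypothesis than the recoverability of \cite{YZ}, which involves gliding rays only. We do not know whether recoverability suffices for interior uniqueness.

In the next two statements, $B\subset\R^{n-1}$ is the closed unit ball, $M=\R\times B$, and $g_0$ is the Minkowski metric.

\begin{cor}\label{cor:hemi}
Let $U=\pM\cap\{x_{n-1}>0\}$ and $V=\pM\cap\{x_{n-1}<0\}$. If \eqref{eq:data} holds with $g_1=g_2=g_0$, then $q_1=q_2$ and $A_2-A_1=d\theta$ on all of $M$, where $\theta|_{\pM}=0$.
\end{cor}

\begin{cor}\label{cor:window}
Let $T'\ge T>3$, $U=(-T,T)\times\partial B$ and $V=(T',T'+3)\times\partial B$. Let $g_1$ be admissible with temporal function $t$, and sufficiently close to $g_0$ in $C^1$ on $([-T,T]\cup[T',T'+3])\times B$. Then, for any admissible $g_2$, \eqref{eq:data} implies gauge equivalence on a neighborhood of $[-T+3,T-3]\times B$.
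\end{cor}

\subsection{Idea of the proof}
Call a source on $U$ a \emph{null control} if its wave vanishes once the source has stopped acting. Near a visible point, an observability estimate lets the receivers recognize null controls. Thus the two operators have the same approximate null controls. We show that this determines an operator near a strictly null-convex point. The use of observability to make up for missing inner products goes back to \cite{LO2,KKLO}.

Our null controls are modeled on the Riemann function of the Klein--Gordon equation, with space and time interchanged. In double null coordinates on Minkowski space, $\Box=-4\partial_u\partial_v+\Delta_z$ annihilates
\begin{equation}\label{eq:model}
\big(H(u)-H(v)\big)\,e^{\tau z_1}J_0\big(\tau\sqrt{-uv}\big),
\end{equation}
where $H$ is the Heaviside function. This solution is supported in the two wedges $uv\le0$. If $z_1$ is the outer normal direction at a boundary point, it decays exponentially into $M$, and its two fronts leave $M$ by null-convexity. Its boundary value is therefore a null control up to an exponentially small error.

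We construct such solutions for the second operator, with the edge $u=v=0$ passing through an arbitrary nearby point $p$, and apply their boundary values to the first operator. The retarded wave vanishes in the past of $p$, the advanced wave vanishes in its future, and the two waves nearly agree. Hence the transport coefficients of the two operators nearly agree at $p$. The error, in a weighted $H^1$ norm, is $O(\tau^{-\infty})$ times the weighted $L^2$ norm of the difference of the operators. In a suitable gauge, that difference is a combination of these errors and their first derivatives, and the estimate closes.

Absorbing a coefficient difference in a weighted norm is the method of Bukhgeim and Klibanov \cite{BuK}. It was combined with progressive waves for time-dependent coefficients in \cite{KRS,ORS2,FO}. The exterior of a double cone plays a central role in \cite{AFO1}, and our passage from local to global follows the layer stripping of \cite{UV,SUV}. The wedge solutions and their use as null controls are the new ingredients.

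\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the tools. Section \ref{sec:null} derives two local conditions from the data and states a local uniqueness theorem under them. That theorem is proved in Sections \ref{sec:optics}--\ref{sec:coeff}. Section \ref{sec:main} proves the main results.

\section{Preliminaries}\label{sec:prelim}

Smooth functions are smooth up to the boundary, and compact supports may meet the boundary.

\subsection{Wave operators}
A \emph{wave operator} for $g$ is a scalar operator $P=g^{ab}\partial_a\partial_b+\cdots$ with smooth complex lower order terms. On an admissible manifold, let $G^+$ and $G^-$ be its retarded and advanced solution operators with zero Dirichlet condition. They map $H^s_{\rm comp}$ to $H^{s+1}_{\rm loc}$ for integers $s\ge0$, and $\supp G^\pm F\subset J^\pm(\supp F)$; see \cite[\S24.1]{Ho}. Put
\[
E=G^+-G^-,\qquad \cN F=\partial_\nu G^+F|_V .
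\]
Define $\Lambda=\Lambda_P^{U,V}$ as in the introduction. It extends by duality to $\mathcal E'(U)$. If $w$ has compact support disjoint from $V$ and its trace $f$ is supported in $U$, then
\begin{equation}\label{eq:LN}
\Lambda f=-\cN Pw .
\end{equation}

\subsection{Gauge equivalence}
A \emph{gauge transform} of $P_2$ is an operator $P_2'$ such that
\begin{equation}\label{eq:equiv}
P_2'(\mu\,\Phi^*w)=\mu e^{2\varphi}\,\Phi^*(P_2w)\quad\text{for all }w,
\end{equation}
where $\Phi$ is a local diffeomorphism, $\mu$ is nowhere zero and $\varphi$ is real. We call $(\Phi,\mu)$ an \emph{equivalence} on $D$ if $P_2'=P_1$ on $D$, and $\Phi=\mathrm{id}$, $\mu=1$ on $D\cap\pM$. Then $\Phi^*g_2=e^{2\varphi}g_1$, and the first order terms in \eqref{eq:equiv} determine $d\mu/\mu$ from $\Phi$.

\begin{lem}\label{lem:unique}
Let $D$ be connected. Two conformal local diffeomorphisms $(D,g_1)\to(M,g_2)$ coincide if they agree on a nonempty open subset of $D$ or of $D\cap\pM$. The same is true of two equivalences.
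\end{lem}

\begin{proof}
For $n\ge3$, a conformal map on a connected manifold is determined by its germ at one point. Suppose that the maps agree on an open part of the boundary. Their differentials agree there, because both are conformal and preserve the inward side. So both carry each null geodesic entering there into the same null geodesic. A nearby interior point is the intersection of two such geodesics, whose images locally meet only once. Hence the maps agree near the boundary. The statement for equivalences follows, since $\Phi$ determines $d\mu/\mu$.
\end{proof}

\begin{lem}\label{lem:translate}
If $P_j=\Box_{g_j,A_j,q_j}$ and \eqref{eq:equiv} holds with $P_2'=P_1$, then $\mu=Ce^{(n-2)\varphi/2}\omega$, where $C>0$ is locally constant and $|\omega|=1$, and \eqref{eq:gauge} holds.
\end{lem}

\begin{proof}
Let $\mu_0=\mu e^{-(n-2)\varphi/2}$. Conformal covariance of $\Box_{g,A,0}-c_n\Scal_g$ turns \eqref{eq:equiv} into
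\[
\mu_0^{-1}\Box_{g_1,A_1,q_1}\mu_0=\Box_{g_1,\Phi^*A_2,q'},\qquad q'+c_n\Scal_{g_1}=e^{2\varphi}\Phi^*(q_2+c_n\Scal_{g_2}).
\]
Thus $\Phi^*A_2=A_1+i\mu_0^{-1}d\mu_0$ and $q'=q_1$. As the $A_j$ are real, $|\mu_0|$ is locally constant.
\end{proof}

\subsection{Broken bicharacteristics, gliding rays and observability}
We use two known facts on admissible manifolds.
\begin{enumerate}
\item[(R1)] Generalized bicharacteristics are broken or gliding. They are uniquely determined by their initial points and depend continuously on them. Along each one, $t$ is strictly monotone and takes all real values. See \cite[\S24.3]{Ho}, \cite[Proposition 2.12]{HU} and \cite[\S2.5]{YZ}.
\item[(R2)] Outside the wave front sets of $Pw$ and $w|_{\pM}$, the boundary wave front set of $w$ is a union of maximally extended generalized bicharacteristics. See \cite{MS} and \cite[Theorem 24.5.3]{Ho}.
\end{enumerate}

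\begin{lem}\label{lem:nondiff}
Let $\Gamma\subset\pM$ be open. The set of light rays meeting $\Gamma$ is open. If $Pw=0$ near $\Gamma$, $w|_\Gamma=0$ and $\partial_\nu w|_\Gamma$ is smooth, then $w$ is smooth near $\Gamma$.
\end{lem}

\begin{proof}
Extend $M$ and $P$ slightly, and let $y\in\Gamma$. By strict null-convexity, every null geodesic through $y$ leaves $M$ at once in at least one direction. By compactness, every light ray passing close to $y$ meets $\Gamma$. This proves the first claim.

Subtract from $w$ a smooth function $w'$ with the same Cauchy data near $y$ and with $Pw'$ flat on the boundary. The zero extension of $w-w'$ solves an equation with smooth right side. Singularities propagate along null geodesics, so it is smooth near $y$.
\end{proof}

\begin{lem}\label{lem:obs}
Let $x_0\notin\overline V$ be $V$-visible. There are a neighborhood $O$ of $x_0$ consisting of $V$-visible points, a compact set $V'\subset V$ and an integer $N'$ such that
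\[
\|EF\|_{H^1(O)}\le C\|\cN F\|_{C^{N'}(V')},\qquad F\in C_c^\infty(O).
\]
\end{lem}

\begin{proof}
For small $\epsilon>0$, all rays through $x_0$ meet $V_+=V\cap\{t>t(x_0)+\epsilon\}$. By (R1) and Lemma \ref{lem:nondiff}, so do all rays through a compact neighborhood $O_0$ of $x_0$.

Consider the finite energy solutions of $Pe=0$, $e|_{\pM}=0$, whose Cauchy data $\mathbf e$ at time $t(x_0)$ are supported in $O_0$ and for which $\partial_\nu e\in C^\infty(V_+)$. They form a Fr\'echet space. Its elements are smooth, by (R2) and Lemma \ref{lem:nondiff}. The closed graph theorem gives a compact $V'\subset V_+$ and $N'$ with
\[
\|\mathbf e\|_{H^2\times H^1}\le C\|\partial_\nu e\|_{C^{N'}(V')}+C\|\mathbf e\|_{H^1\times L^2}.
\]
Take $e=EF$. If $O$ is small, $\mathbf e$ is supported in a small ball, and Poincar\'e's inequality absorbs the last term. Moreover $\partial_\nu e=\cN F$ on $V_+$. The energy estimate finishes the proof.
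\end{proof}

\subsection{Chords}
The following fold construction is familiar from the theory of glancing hypersurfaces \cite{Me}.

\begin{lem}\label{lem:fold}
Let $X$ be a vector field on a manifold with boundary defining function $\rho\ge0$, and suppose that $X\rho=0$ and $X^2\rho<0$ at a boundary point. Near this point, the nontrivial integral curves of $X$ are short arcs, called \emph{chords}, which meet the boundary transversally at both ends. A smooth function on the boundary with equal values at the two ends of every chord extends uniquely to a smooth first integral of $X$. The extension depends smoothly on parameters.
\end{lem}

\begin{proof}
Straighten $X$ and apply the Morse lemma with parameters. This gives coordinates $(s,y_1,y')$ in which $X$ is proportional to $\partial_s$ and $\rho=y_1-s^2$. Any further parameters are included in $y'$. The given function of $(s,y')$ is even in $s$, so by Whitney's theorem \cite{Wh} it equals $f(s^2,y')$ with $f$ smooth. The extension is $f(y_1,y')$.
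\end{proof}

\subsection{Carleman estimates}
We use H\"ormander's uniqueness theorem \cite[Theorem 28.3.4]{Ho} in the following form. Suppose that $d\rho(x_0)$ is spacelike and that $\Hess\rho<0$ on the null vectors in $\ker d\rho(x_0)$. Then a smooth solution of $Pw=0$ that vanishes in $\{\rho<\rho(x_0)\}$ near $x_0$ vanishes near $x_0$. We also need weighted solvability.

\begin{lem}\label{lem:carleman}
Let $P$ be a wave operator near a closed coordinate ball $B_0$. Suppose that $d\psi$ is spacelike and that $\Hess\psi$ is positive definite for some metric conformal to that of $P$. For every integer $s\ge0$ and all large $\tau$, there is a linear right inverse $G_\tau$ of $P$ on $B_0$ with
\[
\|e^{-\tau\psi}G_\tau r\|_{H^s(B_0)}\le C\tau^s\|e^{-\tau\psi}r\|_{H^s(B_0)}.
\]
\end{lem}

\begin{proof}
Let $P_\tau=e^{\tau\psi}P^te^{-\tau\psi}$, $\Theta=(\tau^2+|D|^2)^{1/2}$ and $\|w\|_s=\|\Theta^sw\|_{L^2}$. Convexity of $\psi$ gives the Carleman estimate $\tau^{1/2}\|w\|_1\le C\|P_\tau w\|_0$ for $w$ supported near $B_0$ \cite[Theorem 28.2.3]{Ho}. Apply it to $\kappa\Theta^{-s}w$, where $\kappa$ is a cutoff equal to $1$ near $B_0$ and $\supp w\subset B_0$. The commutator $[P_\tau,\kappa\Theta^{-s}]w$ is $O(\|w\|_{1-s})$ in $L^2$, and $\|(1-\kappa)\Theta^{-s}w\|_1=O(\tau^{-1}\|w\|_{1-s})$. Both errors are absorbed, so $\tau^{1/2}\|w\|_{1-s}\le C\|P_\tau w\|_{-s}$. The claim follows by Hilbert space duality.
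\end{proof}

\section{From Disjoint Data to Null Controls}\label{sec:null}

Let $P_1$ be a wave operator on the admissible manifold $(M,g_1)$. From now on $G^\pm$ and $E$ refer to $P_1$. Let $P_2$ be a wave operator for a metric $g_2$ on a small neighborhood $O\subset M$ of $x_0$. We shrink $O$ whenever convenient, and we treat two cases together.
\begin{itemize}
\item \emph{Boundary case.} Here $x_0\in\pM$, $\rho\geq0$ is a boundary defining function, $\Omega=O$, and $S=Z=O\cap\pM$.
\item \emph{Interior case.} Here $x_0\notin\pM$ lies on a hypersurface $S=\{\rho=0\}\subset O$. We put $\Omega=\{\rho\ge0\}$ and $Z=\{\rho\le0\}$, and we assume that $P_1=P_2$ on $Z$.
\end{itemize}
In both cases $S$ is assumed timelike and strictly null-convex, as the boundary of $\Omega$, for both metrics.

Let $\Sigma_j\subset T^*\Omega\setminus0$ be the null cone bundle of $g_j$, and let $X_j$ be the Hamilton field of $g_j^{-1}(\xi,\xi)$. Lemma \ref{lem:fold} applies to $X_j$ on $\Sigma_j$ at the glancing covectors, where $X_j\rho=0$. If the two induced metrics on $S$ are conformal, there is a fiber preserving diffeomorphism $\iota:\Sigma_1|_S\to\Sigma_2|_S$ that preserves $\xi|_{TS}$ and the sign of $X_j\rho$. Indeed, once the metrics are rescaled to agree on $TS$, it matches the tangential and the normal components. Consider the following conditions.
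\begin{enumerate}
\item[(H1)] The induced metrics on $S$ are conformal. Near each glancing covector over $x_0$, the map $\iota$ takes the two ends of an $X_1$-chord to the two ends of an $X_2$-chord.
\item[(H2)] There are $C$ and $N$ such that, for all $w_1,w_2\in C_c^\infty(O)$ with $w_1=w_2$ on $Z$,
\[
\|E(P_1w_1-P_2w_2)\|_{H^1(O)}\le C\|P_2w_2\|_{H^N(\Omega)}.
\]
\end{enumerate}
In the boundary case, (H2) says that approximate null controls for $P_2$ are approximate null controls for $P_1$.

\begin{thm}\label{thm:core}
Under \textup{(H1)} and \textup{(H2)}, the operator $P_1$ is a gauge transform of $P_2$ near $x_0$, with $\Phi=\mathrm{id}$ and $\mu=1$ on $Z$.
\end{thm}

Before proving this, we check that the data imply its hypotheses.

\begin{prop}\label{prop:hyp}
Let $P_2$ be a wave operator on the admissible manifold $(M,g_2)$, and let $x_0$ be $V$-visible for $g_1$. Then \textup{(H1)} and \textup{(H2)} hold in each of the following situations.
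\begin{enumerate}
\item[(a)] We are in the boundary case, $x_0\in U$, and $\Lambda_{P_1}^{U,V}=\Lambda_{P_2}^{U,V}$.
\item[(b)] A gauge transform identifies $O$ with an interior open subset of $(M,g_2)$. After this identification we are in the interior case, and $\cN_1F=\cN_2F$ for all $F\in C_c^\infty(O)$ supported in $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Condition \textup{(H2)}.} In (a), \eqref{eq:LN} gives $\cN_1P_1w_1=\cN_2P_2w_2$. By Lemma \ref{lem:obs} and the energy estimates for $P_2$, we get $\|EP_1w_1\|_{H^1(O)}\le C\|P_2w_2\|_{H^N}$ for some $N$. The term $EP_2w_2$ obeys the same bound.

In (b), let $F'$ be a smooth extension of $P_2w_2|_\Omega$, supported in a slightly larger neighborhood and with comparable $H^N$ norm. Then $F=P_2w_2-F'$ is supported in $Z$, and $\cN_1F=\cN_2F=-\cN_2F'$. Lemma \ref{lem:obs} bounds $EF$, and $E(P_1w_1-P_2w_2)=-EF-EF'$.

\emph{Condition \textup{(H1)} in \textup{(a)}.} Let $\alpha,\beta\in T^*S$ be the projected ends of a short chord of either metric, and suppose that $\alpha$ is hyperbolic (timelike) for $g_1$. Geometric optics gives a distribution supported near the chord that solves the corresponding equation modulo $C^\infty$. Its trace is $f_\alpha+f_\beta$, with $\WF(f_\alpha)=\R_+\alpha$ and $\WF(f_\beta)=\R_+\beta$. By \eqref{eq:LN}, $\Lambda(f_\alpha+f_\beta)$ is smooth. On the other hand, the $P_1$-wave generated by $f_\alpha$ is singular along a ray that meets $V$. By Lemma \ref{lem:nondiff},
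\[
\WF(\Lambda f_\alpha)=\WF(\Lambda f_\beta)\neq\emptyset .
\]
Now (R1) and (R2) show that
\begin{equation}\label{eq:star}
\text{for both metrics, $\alpha$ and $\beta$ lie on one generalized bicharacteristic,}
\end{equation}
up to positive scaling. The arc between them is short, since the temporal function is monotone along it.

Let $\alpha_0$ be glancing for $g_1$, and let $g_1$-chords shrink to $\alpha_0$. By \eqref{eq:star}, $\alpha_0$ is not elliptic for $g_2$. It is not hyperbolic for $g_2$ either, because successive reflections near a hyperbolic covector stay a positive distance apart. Hence it is glancing for $g_2$, and the induced metrics are proportional. The factor is positive, since by \eqref{eq:star} the $g_1$-hyperbolic covectors near $\alpha_0$ are not $g_2$-elliptic.

Thus \eqref{eq:star} applies to the chords of both metrics. Let $\beta_j$ be the other end of the $X_j$-chord starting at $\alpha$ near $\alpha_0$. The fields $X_1$ and $X_2$ project to the same direction at $\alpha_0$, so there is a function on $O$ that increases strictly along short nearby arcs of both flows. If $\R_+\beta_1\neq\R_+\beta_2$, then \eqref{eq:star} puts $\beta_2$ after $\beta_1$ on the $g_1$-ray, and $\beta_1$ after $\beta_2$ on the $g_2$-ray. This is impossible. Finally, both maps $\alpha\mapsto\beta_j$ preserve the canonical $1$-form, so $\beta_1=\beta_2$.

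\emph{Condition \textup{(H1)} in \textup{(b)}.} Prolong a short $X_1$-chord into the interior of $Z$ at both ends. Take a solution modulo $C^\infty$ whose wave front set is the cone over this bicharacteristic, and cut it off on the two prolongations. This produces sources $F_\alpha,F_\beta$ in the interior of $Z$, with $F_\alpha$ the earlier one. As above, $\cN_1(F_\alpha+F_\beta)$ is smooth and $\cN_1F_\alpha$ is not. By density the same holds for $\cN_2$. So the two prolongations lie on one short $g_2$-bicharacteristic, up to scaling, and the scaling is removed as before.
\end{proof}

\section{Matching Geometric Optics Solutions}\label{sec:optics}

We assume (H1) and (H2) until the end of Section \ref{sec:coeff}. In the boundary case we extend $P_2$ smoothly across $S$, for use in constructions only.

\subsection{The weight and double null coordinates}
Let $\psi_0=-\rho-\epsilon|x-x_0|^2$ with $\epsilon>0$ small. Its $g_2$-Hessian is positive on the null vectors of $T_{x_0}S$. By Finsler's lemma on pairs of quadratic forms, $\Hess\psi_0+\kappa\, g_2^{-1}(d\psi_0,d\psi_0)g_2$ is positive definite on $T_{x_0}S$ for some $\kappa\in\R$. On $T_{x_0}S$ this form is the Hessian of $\psi_0$ for the metric $g=e^{2\kappa\psi_0}g_2$. Put $\psi=e^{k\psi_0}-1$ with $k$ large. Then, near $x_0$,
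\begin{equation}\label{eq:psi}
\psi(x_0)=0,\quad \psi\le-c|x-x_0|^2\text{ on }\Omega,\quad d\psi\text{ is spacelike},\quad \Hess_g\psi>0 .
\end{equation}

The following objects depend smoothly on a point $p$ near $x_0$. Choose $g$-normal coordinates $(Y_0,Y_1,Y')$ centered at $p$, with $Y'\in\R^{n-2}$, in which $g(p)$ is a positive multiple of the Minkowski metric and $dY'_1=d\psi$ at $p$. We take $Y_0$ increasing toward the $g_1$-future along $S$. Let $u,v$ solve the eikonal equation of $g$, with $u=Y_1$ and $v=-Y_1$ on $Y_0=0$, and
\[
u=Y_0+Y_1+O(|Y|^3),\qquad v=Y_0-Y_1+O(|Y|^3).
\]
Let $L$ and $\uL$ be their gradients. We call $\{u=0\}$ and $\{v=0\}$ the \emph{fronts}, and their intersection the \emph{edge}.

Put $z=Y'$ on the edge, and extend $z$ to each front so that it is constant along the null generators. In the coordinates $(u,v,Y')$, extend it further as $z|_{u=0}+z|_{v=0}-z|_{u=v=0}$. Then $z=Y'+O(|Y|^3)$. In the coordinates $y=(u,v,z)$ we have $g^{ab}(y)=g^{ab}(0)+O(|y|^2)$, and convexity of $\psi$ gives
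\begin{equation}\label{eq:Psi}
\psi-\psi(p)\ge\Psi_p:=z_1+c|y|^2
\end{equation}
with a fixed $c>0$.

Let $\zeta$ be the first integral of $L$ equal to $z$ on $v=0$, and let $\uz$ be the first integral of $\uL$ equal to $z$ on $u=0$. Both equal $z$ on the two fronts, and both are $z+O(|y|^3)$. In particular
\begin{equation}\label{eq:zeta}
\psi-\psi(p)\ge\max(\zeta_1,\uz_1).
\end{equation}

\subsection{Phases}

\begin{lem}\label{lem:phase}
There are smooth functions $\tilde u,\tilde v,\tilde\zeta,\tilde\uz$ of $(x,p)$ near $(x_0,x_0)$, equal to $u,v,\zeta,\uz$ for $x\in Z$, with the following properties.
\begin{enumerate}
\item $\tilde u$ and $\tilde v$ solve the eikonal equation of $g_1$, and $\tilde\zeta,\tilde\uz$ are first integrals of their $g_1$-gradients $\tilde L,\tilde\uL$.
\item On $S$, the function $\tilde L\rho$ has the sign of $L\rho$, and the chords of $\tilde L$ and $L$ have the same ends. The same holds for $\tilde\uL$ and $\uL$.
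\item The relation $(u,v,\zeta)\circ\Phi_p=(\tilde u,\tilde v,\tilde\zeta)$ defines a diffeomorphism $\Phi_p$ near $x_0$ that preserves $\Omega$ and fixes $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
We first work on $\Omega$. Fix a hypersurface through $x_0$ transversal to $L$. The components of $\xi-du$ tangent to this hypersurface extend to $n-1$ first integrals of $X_2$ on $\Sigma_2$. They cut out the graph of $du$, and they are coordinates on the fiber over $x_0$. By (H1) and Lemma \ref{lem:fold}, their boundary values, pulled back by $\iota$, extend to smooth first integrals of $X_1$. These are again coordinates on the fiber over $x_0$. Their zero set is therefore an $X_1$-invariant graph $\xi=\vartheta(x)$, and $\iota\vartheta=du$ on $S$.

The chords of $\tilde L=g_1^{-1}\vartheta$ have the same ends as those of $L$. By Lemma \ref{lem:fold}, the functions $u|_S$ and $\zeta|_S$ extend to smooth first integrals $\tilde u,\tilde\zeta$ of $\tilde L$. The method of characteristics, started at a transversal end, gives $d\tilde u=\vartheta$ along every chord, and hence everywhere. The same construction applies to $v$. This proves (1) and (2).

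For (3), take $x=p=x_0$. There $d\zeta_1=a\,d\rho$ with $a<0$, and $d\tilde\zeta_1=\tilde a\,d\rho$. The functions $\zeta_1-a\rho$ and $\tilde\zeta_1-\tilde a\rho$ are critical at $x_0$ and agree on $S$. So their Hessians agree in the common direction of $L$ and $\tilde L$. Thus $aL^2\rho$ is a positive multiple of $\tilde a\tilde L^2\rho$, and $\tilde a<0$. The other $n-1$ functions are coordinates on $S$, and (3) follows.

In the interior case $\iota$ is the identity, so $d\tilde u=du$ on $S$. Where $L\rho\ne0$, the equations determine the Taylor series at $S$. These points are dense in $S$, so $\tilde u-u$ and $\tilde\zeta-\zeta$ are flat on $S$. The same is true for $v$ and $\uz$. We extend all four differences by zero to $Z$.
\end{proof}

Both $\tilde u$ and $\tilde v$ increase along future-directed timelike curves of $g_1$.

\subsection{Amplitudes}
Let $T=[P_2,u]$ be the transport operator along $L$. For any distribution $h$ on $\R$,
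\begin{equation}\label{eq:prog}
P_2\big(b\,h(u)\big)=h'(u)\,Tb+h(u)\,P_2b .
\end{equation}
A \emph{$u$-amplitude} is a sequence $b=(b_k)_{k\ge0}$ of smooth functions with $Tb_k=-P_2b_{k-1}$, where $b_{-1}=0$. For a function $f(u,z)$, let $b[f]$ be the amplitude with $b_0=f$ and $b_k=0$, $k\ge1$, on $v=0$. Every amplitude is a sum of index shifts of such amplitudes. We define $v$-amplitudes $\ub$ and $\ub[f]$ symmetrically, and we define $\tilde u$- and $\tilde v$-amplitudes using $P_1$.

\begin{lem}\label{lem:amp}
For every $u$-amplitude $b$ there is a unique $\tilde u$-amplitude $\tilde b$, on a fixed neighborhood of $x_0$, such that $\tilde b=b$ on $Z$. If $b$ depends smoothly on $p$, so does $\tilde b$. The same holds for $v$-amplitudes.
\end{lem}

\begin{proof}
Fix $p$ and a chord of $\tilde L$. Near this chord, let $b^+$ and $b^-$ be the $\tilde u$-amplitudes that agree with $b$ on $Z$ near its past end and near its future end, respectively. We claim that $b^+=b^-$. Cutting off the initial data, we may assume that all three amplitudes are supported in thin tubes. Put
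\[
w_2=e^{i\lambda u}\sum_{k\le K}(i\lambda)^{-k}b_k,\qquad w^\pm=e^{i\lambda\tilde u}\sum_{k\le K}(i\lambda)^{-k}b_k^\pm,\qquad w_1=\theta w^++(1-\theta)w^- .
\]
Here $\theta(t)$ decreases from $1$ to $0$ in a short time slab in which the tube does not meet $S$. In the interior case, multiply $w_1$ and $w_2$ by one cutoff equal to $1$ near the parts of the tubes in $\Omega$. Then $w_1=w_2$ on $Z$, and
\[
\|P_2w_2\|_{H^N(\Omega)}=O(\lambda^{N-K}),\qquad P_1w_1-P_2w_2=[P_1,\theta](w^+-w^-)+O_{L^2}(\lambda^{-K}).
\]
In the slab, $w^+-w^-$ differs by $O_{H^1}(\lambda^{-K})$ from an exact Dirichlet solution $e$, and $E[P_1,\theta]e=-e$. So (H2) gives $w^+-w^-=O(\lambda^{N-K})$ there. Since $K$ is arbitrary, $b^+=b^-$ in the slab, and hence along the whole chord.

It remains to prove smoothness where the chords degenerate. Suppose that $\tilde b_{k-1}$ is smooth, and let $\tilde T=[P_1,\tilde u]$. Choose smooth solutions of $\tilde Te_0=0$ and $\tilde Te_1=-P_1\tilde b_{k-1}$, with $e_0$ nowhere zero. By the claim, $(b_k-e_1)/e_0$ has equal values at the ends of each chord. Its extension $F$ from Lemma \ref{lem:fold} gives $\tilde b_k=e_1+e_0F$. In the interior case, $\tilde b_k-b_k$ is flat on $S$ as before.
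\end{proof}

\subsection{Choice of gauge}
Conditions (H1) and (H2) are preserved by gauge transforms of $P_2$ that have $\Phi=\mathrm{id}$ and $\mu=1$ on $Z$, and also $\varphi=0$ on $Z$ in the interior case. Indeed, such a transform changes $P_2w_2$ only in $\Omega$, by a term bounded in $L^2$ by $C\|P_2w_2\|_{L^2(\Omega)}$. We make three such transforms.

Since $\Phi_p$ fixes $Z$ for all $p$, we have $\partial_p\Phi_p=0$ on $Z$. By the implicit function theorem, the equation $p=\Phi_p(x)$ defines a diffeomorphism $p=\Phi(x)$ that fixes $Z$, with $d\Phi=d\Phi_{x_0}$ at $x_0$. We pull back $P_2$, $g$, $\psi$ and the coordinates $y$ by $\Phi$, and relabel $p$ accordingly. We then have $\Phi_p(p)=p$, that is,
\begin{equation}\label{eq:g1}
(\tilde u,\tilde v,\tilde\zeta)(p)=0 .
\end{equation}
Two solutions of $Tb_0=0$, one of them nowhere zero, differ by a factor that is a function of $(u,\zeta)$. So $\tilde b_0(p)=\mu(p)b_0(p)$ with a smooth nowhere vanishing $\mu$ independent of $b$. Conjugating $P_2$ by $\mu$, we arrange that
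\begin{equation}\label{eq:g2}
\tilde b_0(p)=b_0(p)\quad\text{for every $u$-amplitude.}
\end{equation}
Finally, we multiply $P_2$ by a positive function so that
\begin{equation}\label{eq:g3}
g_1^{-1}(du,dv)=g_2^{-1}(du,dv)\quad\text{at }p .
\end{equation}
This is possible because both sides are negative at $x_0$, where now $du=d\tilde u$ and $dv=d\tilde v$.

Put $Q=P_1-P_2$. Theorem \ref{thm:core} will follow if $Q=0$ near $x_0$.

\section{Solutions Supported in Two Wedges}\label{sec:wedge}

We first fix some cutoffs. Let $B_0$ be a small ball about $x_0$. We require that the objects of Section \ref{sec:optics} be defined on a neighborhood containing $B_0$, its images under the $\Phi_p$, the chords through $B_0$, and the $g_1$-causal curves joining points of $B_0$. Let $\chi$ be a cutoff supported in the interior of $B_0$ and equal to $1$ near $x_0$. Choose $\chi_1\in C^\infty(O)$, equal to $1$ near $\Omega$, such that $\psi<0$ on $\supp\chi_1\cap\supp d\chi$. In the boundary case $\chi_1=1$.

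Fix $\delta>0$ so small that
\begin{equation}\label{eq:cut}
\psi\le-4\delta\quad\text{on }\supp\chi_1\cap\supp d\chi,
\end{equation}
and that $\chi=1$ near all chords of $\tilde L$ and $\tilde\uL$ whose ends lie in $\{\psi\ge-3\delta\}$. From now on, $p$ ranges over a small closed half-ball $\Pi\subset\Omega$ centered at $x_0$, on which $\chi=1$ and $\psi\ge-\delta$.

Let $\eta\in C^\infty(\R)$ vanish on $(-\infty,-2\delta]$ and equal $1$ on $[-\delta,\infty)$. A \emph{test datum} is a function
\[
f=e^{\tau z_1}\eta(z_1)f_0(u,z),
\]
where $f_0$ is a polynomial whose coefficients are smooth in $p$ and independent of $\tau$. Put $H_j(s)=s_+^j/j!$ for $j\ge0$, and define $H_j$ for $j<0$ by $H_{j-1}=H_j'$. Fix $K=N+2n+7$.

\begin{prop}\label{prop:wedge}
Let $f$ be a test datum, and let $m,J\ge0$ be integers. For large $\tau$ there is a distribution $W=W_{p,\tau}$, supported in $\{uv\le0,\ z_1\ge-2\delta\}$, with the following properties.
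\begin{enumerate}
\item We have
\begin{equation}\label{eq:W}
W=\sum_{k\le m+K}b_kH_{k-m}(u)-\sum_{k\le K}\ub_kH_k(v)+W',\qquad W'\in C^K .
\end{equation}
Here $b$ and $\ub$ are amplitudes supported in $\{\psi\ge-3\delta\}$, with $b_k=b_k[f]$ for $k\le m$, and $\ub_0=b_m$ on the edge.
\item The function $r=P_2W$ is of class $C^{K-2}$ in $(y,p)$, and
\begin{equation}\label{eq:r}
|\partial_{y,p}^\alpha r|\le C\tau^{-J}e^{\tau\Psi_p},\qquad |\alpha|\le K-2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Normal form.} After multiplication by a positive function, $P_2$ becomes $P=-4\partial_u\partial_v+\cR$, where
\[
\cR=\Delta_z+(a\cdot\partial_z+\beta)\partial_u+(\underline a\cdot\partial_z+\underline\beta)\partial_v+a^{jk}\partial_{z_j}\partial_{z_k}+\beta'\cdot\partial_z+\gamma .
\]
The coefficients $a,\underline a,a^{jk}$ are $O(|y|^2)$. As $z$ is constant along the generators of the fronts, $a=0$ on $u=0$ and $\underline a=0$ on $v=0$. Conjugating by the exponential of
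\[
\tfrac14\int_0^v\beta(0,v',z)\,dv'+\tfrac14\int_0^u\underline\beta(u',0,z)\,du',
\]
we may also assume that $\beta=0$ on $u=0$ and $\underline\beta=0$ on $v=0$. These changes multiply the amplitudes by a smooth factor independent of $\tau$, and we undo them at the end. Now $\cR$ preserves divisibility by each power of $uv$. The transport operators on $u=0$ and $v=0$ are $-4\partial_v$ and $-4\partial_u$, respectively.

\emph{The singular part.} Start with $b=b[f]$. Let $I=\frac14\int_0^u\int_0^v$, and put
\[
R^0=\sum_{j=0}^K(I\cR)^j\,b_m(0,v,z),\qquad W^0=\sum_{k<m}b_kH_{k-m}(u)+\big(H(u)-H(v)\big)R^0 .
\]
Then $PR^0=\cR(I\cR)^Kb_m(0,v,z)$ is divisible by $(uv)^K$. Also $R^0=b_m$ on $u=0$, and $\partial_uR^0=0$ on $v=0$. By \eqref{eq:prog}, all terms supported on the fronts cancel, and
\[
PW^0=\big(H(u)-H(v)\big)e^{\tau z_1}F_0,\qquad F_0=e^{-\tau z_1}PR^0 .
\]
Since $\zeta=z$ on $u=0$, the function $F_0$ is a polynomial in $\tau$ with smooth coefficients. Both $W^0$ and $F_0$ are supported in $z_1\ge-2\delta$.

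Let us put $W^0$ in the form \eqref{eq:W}. Suppose that
\[
H(u)R^0-\sum_{m\le k\le m+K}b_kH_{k-m}(u)=c\,H_j(u)
\]
with $c$ smooth and $1\le j\le K$. This is true initially with $j=1$. Applying $P$ shows that $Tc=0$ on $u=0$. Add to $b$ the amplitude with initial datum $c(0,0,z)$, with its index shifted by $m+j$. This raises $j$ by one. At $j=K+1$ the remainder is $C^K$. The same procedure, starting from $j=0$ and $\ub=0$, applies to $H(v)R^0$. All initial data are supported in $z_1\ge-2\delta$, so \eqref{eq:zeta} gives the asserted supports.

\emph{The correction.} Let $\ell=\tau^{-2/5}$. We work on each of the two closed wedge boxes in $\{uv\le0,\ |u|,|v|,|z|\le\ell\}$. Consider smooth functions that are divisible by $(uv)^K$ and are polynomials of bounded degree in $z$, with the norm
\[
\|F\|_*=\max_{|z|\le\ell}\sum_{|\alpha|\le K}\|(\ell\partial_{u,v})^\alpha F(\cdot,z)\|_{L^2(du\,dv)} .
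\]
Write $e^{-\tau z_1}Pe^{\tau z_1}=\cL_0+\cL_1+\cL_2$, where
\[
\cL_0=-4\partial_u\partial_v+\tau^2,\qquad \cL_1=2\tau\partial_{z_1}+\Delta_z .
\]
The solution of $\cL_0R=F$ that vanishes on the fronts is $R=-\sum_{j\ge0}\tau^{2j}I^{j+1}F$. It is divisible by $(uv)^{K+1}$. In the variables $s=(u-v)/2$ and $s'=(u+v)/2$, we have $\cL_0=\partial_s^2-\partial_{s'}^2+\tau^2$, and the wedges are $|s'|\le|s|$. With $|s|$ as time, the energy density $|\partial_sR|^2+|\partial_{s'}R|^2+\tau^2|R|^2$ is positive. Its flux is zero through the fronts and outgoing through the other two sides. The energy estimate, applied to $R$ and to its derivatives of order at most $K$, gives
\begin{equation}\label{eq:KG}
\tau\|R\|_*+\|\nabla_{u,v}R\|_*\le C\ell\|F\|_* .
\end{equation}

On polynomials of bounded degree, $\partial_z$ has norm $O(\ell^{-1})$, and $\ell^{-1}\le\tau$. Thus $\cL_1\cL_0^{-1}$ is bounded uniformly in $\tau$. It lowers the degree in $z$, so the sum
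\[
\cS=\cL_0^{-1}\sum_{j\ge0}(-\cL_1\cL_0^{-1})^j
\]
is finite. It is a right inverse of $\cL_0+\cL_1$, and $R=\cS F$ still obeys \eqref{eq:KG}.

Replace $F_0$ and the coefficients of $\cL_2$ by their Taylor polynomials in $z$ of a large degree $J'$, and call the results $F_0'$ and $\cL_2'$. The bounds $a,\underline a,a^{jk}=O(\ell^2)$ and $\tau\ell^2\ge1$ give
\[
\|\cL_2'R\|_*\le C\tau\ell^2\big(\tau\|R\|_*+\|\nabla_{u,v}R\|_*\big).
\]
Therefore $\|\cL_2'\cS F\|_*\le C\tau\ell^3\|F\|_*=C\tau^{-1/5}\|F\|_*$. Set
\[
R^1=-\cS\sum_{j<J'}(-\cL_2'\cS)^jF_0' .
\]
Only finitely many degrees in $z$ occur. The function $R^1$ is $O(\tau^{C_0})$, with $C_0$ independent of $J'$, and
\[
F_0+(\cL_0+\cL_1+\cL_2)R^1=(-\cL_2'\cS)^{J'}F_0'+(F_0-F_0')+(\cL_2-\cL_2')R^1=O(\tau^{C_0-J'/5}).
\]
Derivatives in $p$ obey the same bounds, because $\cS$ does not depend on $p$ and the $p$-derivatives of $a,\underline a,a^{jk}$ are still $O(|y|^2)$. By Sobolev embedding in $(u,v)$, these bounds hold pointwise with $K-2$ derivatives, after increasing $C_0$.

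Let $\chi_0$ be a cutoff equal to $1$ near $0$ and supported in the unit ball. Define
\[
W=W^0+\big(H(u)-H(v)\big)\chi_0(y/\ell)\,e^{\tau z_1}R^1 .
\]
The added term is $C^K$. Where $\chi_0(y/\ell)=1$, estimate \eqref{eq:r} holds if $J'$ is large. Elsewhere $r$ and its derivatives are $O(\tau^{C}e^{\tau z_1})$, while $\tau|y|^2\ge c\tau^{1/5}$. So \eqref{eq:r} holds there as well.
\end{proof}

\section{Comparison of Amplitudes at the Edge}\label{sec:edge}

Let $|Q|$ be the sum of the moduli of the coefficients of $Q$ in a fixed chart, and put
\[
\cQ(\tau)=\big\|e^{\tau\psi}|Q|\big\|_{L^2(\Omega)}+e^{-\delta\tau}.
\]
A function $\varepsilon$ on $\Pi$, possibly depending on $\tau$, is \emph{negligible} if for every $J$ and all large $\tau$
\begin{equation}\label{eq:negl}
\|e^{\tau\psi}\varepsilon\|_{H^1(\Pi)}\le C_J\tau^{-J}\cQ(\tau).
\end{equation}
Multiplication by a power of $\tau$ or by a fixed smooth function preserves this property. For a $u$- or $v$-amplitude depending on $p$, write
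\[
\Delta_kb(p)=\tilde b_k(p)-b_k(p).
\]

\begin{prop}\label{prop:edge}
For the amplitudes in Proposition \ref{prop:wedge}, the function $\Delta_mb-\Delta_0\ub$ is negligible. The same holds with the roles of $u$ and $v$ interchanged.
\end{prop}

The remainder $r$ is small, but it is not small in comparison with $Q$. We must therefore use its support. If the two metrics were equal, $r$ could not influence the point $p$ at all. The next two lemmas quantify this.

\begin{lem}\label{lem:mismatch}
Let $\sigma=|\tilde u-u|+|\tilde v-v|$. Then $e^{\tau\psi}\sigma^{n+4}\le C\tau^n\cQ(\tau)$ on $O\cap B_0$, uniformly in $p$.
\end{lem}

\begin{proof}
Let $x\in\Omega$, since $\sigma=0$ on $Z$. Put $h=g_1^{-1}-g_2^{-1}$. The function $\psi$ is convex along the $L$-chord through $x$. So a part $\Gamma$ of this chord joins $x$ to a point $x'\in S$ within $\{\psi\ge\psi(x)\}$. Let $a=\max_\Gamma(|h|+|\nabla h|)$.

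The discriminant $g_j^{-1}(\xi,d\rho)^2-g_j^{-1}(d\rho,d\rho)g_j^{-1}(\xi,\xi)$ depends only on $\xi|_{TS}$. Hence, at $x'$,
\[
g_1^{-1}(d\tilde u,d\rho)^2=g_2^{-1}(du,d\rho)^2+O(a).
\]
The two square roots have the same sign, by Lemma \ref{lem:phase}. Thus $d\tilde u-du=O(a^{1/2})$ at $x'$. Differentiating the two eikonal equations gives, on $\Gamma$,
\[
|L\,\nabla(\tilde u-u)|\le C|\nabla(\tilde u-u)|+Ca .
\]
Gronwall's inequality and $\tilde u(x')=u(x')$ yield $|\tilde u(x)-u(x)|\le Ca^{1/2}$.

Consider the part of $\Omega$ within distance $\epsilon a/\tau$ of a point where the maximum $a$ is attained, with $\epsilon$ small and fixed. There $e^{\tau\psi}\ge ce^{\tau\psi(x)}$. Comparing $h$ with its first order Taylor polynomial shows that its $L^2$ norm on this set is at least $ca(a/\tau)^{n/2+1}$. Therefore $e^{\tau\psi(x)}a^{n/2+2}\le C\tau^{n}\cQ(\tau)$. The argument for $v$ is the same.
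\end{proof}

\begin{lem}\label{lem:rem}
For $r=r_p$ as in Proposition \ref{prop:wedge}, the function $p\mapsto e^{\tau\psi(p)}E(\chi_1\chi r_p)(p)$ is $O(\tau^{n+1-J}\cQ(\tau))$ in $C^1(\Pi)$.
\end{lem}

\begin{proof}
Let $F$ be $\chi_1\chi r_p$ or one of its first $p$-derivatives. It is supported in $uv\le0$. At a point where also $\tilde u\tilde v\ge0$, we have $\min(|u|,|v|)\le\sigma$. Apply Taylor's formula along the coordinate segment from the nearer front, on which $\Psi_p$ is largest at the given point. By \eqref{eq:r}, \eqref{eq:Psi} and Lemma \ref{lem:mismatch},
\[
e^{\tau\psi(p)}|\partial_x^\alpha F|\le C\tau^{-J}e^{\tau\psi}\sigma^{n+4}\le C\tau^{n-J}\cQ(\tau)\quad\text{on }\{\tilde u\tilde v\ge0\},\qquad|\alpha|\le n .
\]
The functions $\tilde u,\tilde v,\rho$ have independent differentials. So finite order reflections in $\tilde u$ and $\tilde v$ extend $F$ from the quadrant $\{\tilde u\le0,\tilde v\le0\}$ to a function supported in $B_0$ with the same $C^n$ bound. By \eqref{eq:g1}, this quadrant contains $J^-(p)\cap B_0$. Replacing $F$ by the extension therefore changes neither $G^+F(p)$ nor $\nabla G^+F(p)$. Both are bounded by the $C^n$ norm of the source, by the energy estimate and Sobolev embedding. For $G^-$ use the opposite quadrant.
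\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
The function $\varepsilon=\Delta_mb-\Delta_0\ub$ does not depend on $J$. We take $J$ arbitrarily large.

\emph{Step 1: an exact formula.} Transfer \eqref{eq:W} to the first operator by setting
\[
\widetilde W=\sum_{k\le m+K}\tilde b_kH_{k-m}(\tilde u)-\sum_{k\le K}\tilde\ub_kH_k(\tilde v)+W'\circ\Phi_p .
\]
Then $\widetilde W=W$ on $Z$. By the choice of $\delta$, the amplitudes vanish on $\supp\chi_1\cap\supp d\chi$. So \eqref{eq:prog} shows that $F=\chi_1P_1(\chi\widetilde W)$ is of class $C^{K-2}$. We claim that
\begin{equation}\label{eq:edge}
EF(p)=-\varepsilon(p).
\end{equation}

Both $W$ and the two sums in \eqref{eq:W} vanish in $\{u<0,v<0\}$, and hence so does $W'$. Thus $F$ vanishes in $\{\tilde u<0,\tilde v<0\}$, and $G^+F(p)=0$.

Now replace $H_j$ in \eqref{eq:W} by $H_j(s)-s^j/j!$ for each $j\ge0$. All profiles are then supported in $s\le0$, and $W'$ is replaced by $W'+\pi$, where
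\[
\pi=\sum_{j=0}^K\frac{b_{m+j}\,u^j-\ub_j\,v^j}{j!}.
\]
Let $\widetilde W^-$ be the transfer of this second decomposition. Since $W$ also vanishes in $\{u>0,v>0\}$, the same argument gives $G^-\big(\chi_1P_1(\chi\widetilde W^-)\big)(p)=0$. Moreover
\[
\widetilde W-\widetilde W^-=\tilde\pi-\pi\circ\Phi_p,
\]
where $\tilde\pi$ is formed from $\tilde b,\tilde\ub,\tilde u,\tilde v$. This difference is smooth, vanishes on $Z$, and equals $\varepsilon(p)$ at $p$, by \eqref{eq:g1}. On compactly supported functions with zero Dirichlet trace, $G^-P_1$ is the identity. Hence $G^-F(p)=\varepsilon(p)$, which proves \eqref{eq:edge}.

\emph{Step 2: a null control.} Use Lemma \ref{lem:carleman} for $P_2$ with $s=N+n+2$, and put $\varrho=-G_\tau r$. The operator $G_\tau$ does not depend on $p$. So \eqref{eq:r} and \eqref{eq:Psi} give
\begin{equation}\label{eq:varrho}
\big\|e^{-\tau\psi}\partial_p^\beta(e^{\tau\psi(p)}\varrho)\big\|_{H^s(B_0)}\le C\tau^{C_1-J},\qquad|\beta|\le n+1 .
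\end{equation}
Here and below, $C_1$ denotes exponents independent of $J$. Set
\[
w_1=\chi(\widetilde W+\varrho),\qquad w_2=\chi(W+\varrho).
\]
On $\supp W$ we have $\psi\ge-3\delta$. By \eqref{eq:cut}, it follows that
\begin{equation}\label{eq:pair}
P_2w_2=[P_2,\chi]\varrho\ \text{ in }\Omega,\qquad P_1w_1-P_2w_2=F-\chi_1\chi r+Q(\chi\varrho).
\end{equation}

Inequality (H2) applies to this pair. To see this, mollify all the profiles $H_j$ with one mollifier. This preserves the relations $H_j'=H_{j-1}$ and the equality on $Z$. By \eqref{eq:prog}, the sources converge in $L^2$ and in $H^N(\Omega)$, respectively. Next approximate $\chi(W'+\varrho)$ in $H^{N+2}$ by smooth functions, and approximate $\chi(W'\circ\Phi_p-W')$ in $H^2$ by smooth functions vanishing on $Z$. The same argument applies to linear combinations of such pairs. Taking difference quotients, we get (H2) for their $p$-derivatives as well.

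\emph{Step 3: restriction to the diagonal.} Put
\[
e(x,p)=e^{\tau\psi(p)}\big(EQ(\chi\varrho)-E(P_1w_1-P_2w_2)\big)(x).
\]
By \eqref{eq:varrho} and Sobolev embedding, $\partial_p^\beta(e^{\tau\psi(p)}\varrho)$ and its first two $x$-derivatives are $O(\tau^{C_1-J}e^{\tau\psi})$. The energy estimate therefore bounds the first term of $e$ by the weighted $L^2$ norm of $|Q|$. The second term is bounded by (H2), since $[P_2,\chi]\varrho$ is supported, in $\Omega$, where $\psi\le-4\delta$. Thus
\[
\sup_p\|\partial_p^\beta e(\cdot,p)\|_{H^1(O)}\le C\tau^{C_1-J}\cQ(\tau),\qquad|\beta|\le n+1 .
\]
Apply Sobolev embedding in $p$ for each fixed $x$, and integrate in $x$. This gives the same bound for $\|e(p,p)\|_{H^1(\Pi)}$. By \eqref{eq:edge} and \eqref{eq:pair},
\[
e^{\tau\psi(p)}\varepsilon(p)=e(p,p)-e^{\tau\psi(p)}E(\chi_1\chi r_p)(p).
\]
Lemma \ref{lem:rem} completes the proof. We have not used \eqref{eq:g2}, and the arguments of Sections \ref{sec:wedge} and \ref{sec:edge} are symmetric in $u$ and $v$.
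\end{proof}

\section{Determination of the Coefficients}\label{sec:coeff}

We first remove the exponential from the test data.

\begin{lem}\label{lem:all}
Let $b$ be a $u$- or $v$-amplitude that is smooth in $p$ and independent of $\tau$. Then $\Delta_kb$ is negligible for every $k$.
\end{lem}

\begin{proof}
We begin with $v$-amplitudes. Put $d(p)=\tilde\uz(p)$. The transport equations are integrated along curves on which $(v,\uz)$, or $(\tilde v,\tilde\uz)$, is constant. Since $\tilde v(p)=0$, induction on $k$ gives
\begin{equation}\label{eq:ck}
\tilde\ub_k[f](p)=\sum_{|\alpha|\le2k}c_{k\alpha}(p)\,\partial^\alpha f(0,d(p)).
\end{equation}
Testing on polynomials centered at $(0,d(p))$ and using Lemma \ref{lem:amp}, we see that the $c_{k\alpha}$ are smooth. Also $\ub_0[f](p)=f(0,0)$, and $\ub_k[f](p)=0$ for $k\ge1$. It is thus enough to show that $d$, $c_{00}-1$, and the $c_{k\alpha}$ with $k\ge1$ are negligible.

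Apply Proposition \ref{prop:edge} with $m=0$, and with $f_0=1$ and $f_0=z_j$. By \eqref{eq:g2}, the functions
\[
\varepsilon_0=c_{00}\,e^{\tau d_1}\eta(d_1)-1,\qquad\varepsilon_j=(1+\varepsilon_0)d_j
\]
are negligible. Hence so is $d_j=\varepsilon_j-d_j\varepsilon_0$.

Where $\tau|d|>1$, any fixed smooth function and its gradient are bounded by $C\tau|d|$. So it remains to estimate $c_{00}-1$ and the $c_{k\alpha}$ on the set $\tau|d|\le1$. There $\eta=1$ near $d_1$, the factor $e^{-\tau d_1}$ is bounded, and its gradient is $O(\tau|\nabla d|)$. The identity
\[
c_{00}-1=e^{-\tau d_1}\varepsilon_0+(e^{-\tau d_1}-1)
\]
now shows that $c_{00}-1$ is negligible.

For $k\ge1$, use Proposition \ref{prop:edge} with $m=k$ and with $u,v$ interchanged. Since $\ub_k[f]$ vanishes on the edge, the term $\Delta_0$ is zero. So \eqref{eq:ck} is negligible for every test datum. Take $f_0=(v,z-d(p))^\alpha/\alpha!$. On $\tau|d|\le1$, the right side of \eqref{eq:ck} is $e^{\tau d_1}$ times the sum of $c_{k\alpha}$ and a combination of the $c_{k\gamma}$ with $|\gamma|>|\alpha|$, whose coefficients are polynomial in $\tau$. Descending induction on $|\alpha|$ shows that all the $c_{k\alpha}$ are negligible.

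For $u$-amplitudes, $\Delta_0b=0$ by \eqref{eq:g2}, and the last argument applies with $d=0$, by \eqref{eq:g1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $\cM$ be the $C^\infty(\Pi)$-module generated by the smooth, $\tau$-independent negligible functions and their first derivatives. By \eqref{eq:negl}, its elements satisfy
\begin{equation}\label{eq:module}
\|e^{\tau\psi}\varepsilon\|_{L^2(\Pi)}\le C\tau^{-1}\cQ(\tau).
\end{equation}
We show that all coefficients of $Q$ belong to $\cM$.

For a $u$-amplitude as in Lemma \ref{lem:all}, form the formal series
\[
\Xi_p=e^{i\lambda u}\sum_{k\ge0}(i\lambda)^{-k}b_k,\qquad\widetilde\Xi_p=e^{i\lambda\tilde u}\sum_{k\ge0}(i\lambda)^{-k}\tilde b_k .
\]
They satisfy $P_2\Xi_p=0$ and $P_1\widetilde\Xi_p=0$, and they agree on $Z$. These properties persist under differentiation in $p$. Hence $(i\lambda)^{-|\beta|}\partial_p^\beta\Xi_p$ is the series of another $u$-amplitude $b^\beta$. By uniqueness in Lemma \ref{lem:amp}, $(i\lambda)^{-|\beta|}\partial_p^\beta\widetilde\Xi_p$ is the series of $\tilde b^\beta$. Both phases vanish at $p$, so
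\[
\partial_p^\beta(\widetilde\Xi_p-\Xi_p)(x)\big|_{x=p}=\sum_{k\ge0}(i\lambda)^{|\beta|-k}\Delta_kb^\beta(p).
\]
On the diagonal $x=p$, a derivative in $x$ is the total derivative minus the derivative in $p$. Since $Q\Xi_p=P_1(\Xi_p-\widetilde\Xi_p)$, we obtain
\begin{equation}\label{eq:chain}
(Q\Xi_p)(p)=\sum_{|\beta|+|\gamma|\le2}\ \sum_{k\ge0}(i\lambda)^{|\beta|-k}\,a_{\beta\gamma}(p)\,\partial^\gamma(\Delta_kb^\beta)(p),
\end{equation}
with smooth $a_{\beta\gamma}$.

A positive power of $\lambda$ requires $|\beta|\ge1$, and then $|\gamma|\le1$. So the coefficients of $\lambda^2$ and $\lambda$ belong to $\cM$, and the same is true for $v$-amplitudes. In the coefficient of $\lambda^0$, the only terms with $|\gamma|=2$ contain $\Delta_0b$, which vanishes for $u$-amplitudes by \eqref{eq:g2}. For $u$-amplitudes, this coefficient therefore belongs to $\cM$ as well.

In the coordinates $y=(u,v,z)$ centered at $p$, write $Q=h^{ab}\partial_a\partial_b+l^a\partial_a+l$, with coefficients evaluated at $p$. By \eqref{eq:g3}, $h^{uv}=0$. The coefficients of $(i\lambda)^2$, $i\lambda$ and $1$ on the left of \eqref{eq:chain} are
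\[
h^{uu}b_0,\qquad(2h^{ua}\partial_a+l^u)b_0+h^{uu}b_1,\qquad Qb_0+(2h^{ua}\partial_a+l^u)b_1+h^{uu}b_2 .
\]
Take $b=b[1]$ and $b=b[z_j]$ in the first two. This shows that $h^{uu},l^u,h^{uz_j}\in\cM$. The $v$-amplitudes give $h^{vv},l^v,h^{vz_j}\in\cM$. Modulo $\cM$, the operator $Q$ now contains only $z$-derivatives. The third expression, with $b=b[1]$, $b[z_j]$ and $b[z_jz_k]$, shows that the remaining coefficients belong to $\cM$.

By \eqref{eq:psi}, there is $0<\delta_1\le\delta$ such that $\psi\le-\delta_1$ on $\Omega\setminus\Pi$. So \eqref{eq:module} gives
\[
\big\|e^{\tau\psi}|Q|\big\|_{L^2(\Pi)}\le C\tau^{-1}\big\|e^{\tau\psi}|Q|\big\|_{L^2(\Pi)}+Ce^{-\delta_1\tau}.
\]
Absorb the first term on the right and let $\tau\to\infty$. We conclude that $Q=0$ on $\Pi\cap\{\psi>-\delta_1\}$, which is a neighborhood of $x_0$ in $\Omega$. In the interior case, $Q=0$ on $Z$ by assumption.
\end{proof}

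\section{Proof of Main Theorems}\label{sec:main}

Let $P_j$ be wave operators on the admissible manifolds $(M,g_j)$, with $\Lambda^{U,V}_{P_1}=\Lambda^{U,V}_{P_2}$. Proposition \ref{prop:hyp}(a) and Theorem \ref{thm:core} give an equivalence near every $V$-visible point of $U$. To continue it, let $D=\{\rho<0\}$ be foliated from $U$ and consist of $V$-visible points. Write $D_s=\{\rho<s\}$.

\begin{lem}\label{lem:extend}
Let $(\Phi,\mu)$ be an equivalence on $D_s$, with $s<0$, and let $x_0\notin\pM$ satisfy $\rho(x_0)=s$. Then $\Phi$, $\mu$ and $\varphi$ extend smoothly to a neighborhood of $x_0$, where $\mu\ne0$ and $\Phi$ is a diffeomorphism onto an open subset of $M\setminus\pM$.
\end{lem}

\begin{proof}
Fill a one-sided neighborhood of $x_0$ by a smooth family of future-directed, affinely parametrized null geodesics $\gamma_a(\sigma)$, $-\epsilon\le\sigma\le0$, that end transversally on $\{\rho=s\}$, with $\gamma_0(0)=x_0$. For $\sigma<0$ we have $\Phi(\gamma_a(\sigma))=\Gamma_a(\theta_a(\sigma))$. Here $\Gamma_a$ is a smooth family of affinely parametrized null geodesics of $g_2$, and $\theta_a'=e^{2\varphi}$.

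Since $\{\rho=s\}$ is timelike, the points $\gamma_0(\sigma)$ with $\sigma$ near $0$ can be joined to one fixed point by future-directed timelike curves in $D_s$. Hence the temporal function of $g_2$ is bounded along $\Phi\circ\gamma_0$. By (R1), $\theta_0(\sigma)$ has a finite limit as $\sigma\to0$. We prolong the $\Gamma_a$ beyond this limit in a slight extension of $(M,g_2)$.

We use the conformal invariance of projective parameters on null geodesics. The transformation law of the Ricci tensor gives the Schwarzian derivative
\[
\{\theta_a,\sigma\}=\tfrac2{n-2}\big(\Ric_{g_1}(\dot\gamma_a,\dot\gamma_a)-(\theta_a')^2\Ric_{g_2}(\dot\Gamma_a,\dot\Gamma_a)\big).
\]
Consequently $\pi_{2,a}\circ\theta_a=\pi_{1,a}$, where $\pi_{j,a}$ is the ratio of two independent solutions of $f''+\frac1{n-2}\Ric_{g_j}f=0$ along the respective geodesic, with initial values matched at $\sigma=-\epsilon$. The maps $\pi_{j,a}$ are local diffeomorphisms into $\R P^1$ and depend smoothly on $a$. Thus $\theta_a(\sigma)$ extends smoothly across $\sigma=0$, with positive derivative. It follows that $\Phi$ and $\varphi$ are smooth up to $\{\rho=s\}$ near $x_0$, and that $d\Phi$ is invertible there. Then $d\mu/\mu$ is smooth up to this hypersurface, so $\mu$ is smooth and nonzero there. Extend all three smoothly.

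A short null geodesic tangent to $\{\rho=s\}$ at $x_0$ lies in $D_s$ on both sides of $x_0$. Its image is an unbroken null geodesic in $M$ through $\Phi(x_0)$. Strict null-convexity of $\pM$ for $g_2$ excludes $\Phi(x_0)\in\pM$.
\end{proof}

\begin{lem}\label{lem:sources}
Let $(\Phi,\mu)$ be an equivalence on $D_s$ with $\Phi$ injective. Then
\[
\cN_1F=\cN_2\big((\mu^{-1}e^{-2\varphi}F)\circ\Phi^{-1}\big),\qquad F\in C_c^\infty(D_s).
\]
\end{lem}

\begin{proof}
Let $h$ be a smooth density compactly supported in $V$. Solving the transposed equations backward in time, we find smooth densities $k_j$ on $M$ with $\int_MFk_j=\int_V(\cN_jF)h$. Put $k=k_1-\mu^{-1}e^{-2\varphi}\Phi^*k_2$ on $D_s$.

For $w\in C_c^\infty(D_s)$, the functions $w$ and $(w/\mu)\circ\Phi^{-1}$ have the same trace, which is supported in $U$. By \eqref{eq:LN}, \eqref{eq:equiv} and the equality of the DN maps, $\int(P_1w)k=0$. So $P_1^tk=0$, and $k$ has zero Cauchy data on $D_s\cap\pM$. H\"ormander's uniqueness theorem shows that $k$ vanishes near $D_s\cap\pM$. If $k\neq0$, then $\rho$ attains its minimum on $\supp k$ at an interior point, which contradicts the same theorem.
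\end{proof}

\begin{prop}\label{prop:global}
There is an equivalence on $D$ with $\Phi$ injective.
\end{prop}

\begin{proof}
The function $\rho$ has no interior critical point in $D$, so every component of $D_s$ meets $\pM$. By Lemma \ref{lem:unique}, an equivalence on $D_s$ is unique. Hence there is a largest $s\le0$ for which an injective one exists; note that $D_s$ is empty for $s\le\min\rho$. Suppose that $s<0$, and let $\rho(x_0)=s$.

If $x_0\notin\pM$, then Lemmas \ref{lem:extend} and \ref{lem:sources} put us in situation (b) of Proposition \ref{prop:hyp}. Theorem \ref{thm:core} extends the equivalence to a neighborhood of $x_0$.

If $x_0\in\pM$, then $x_0\in U$, and we already have an equivalence near $x_0$. A nearby interior point of $D_s$ lies on a short null chord. Along this chord all interior critical points of $\rho$ are strict maxima, so in one direction the chord reaches $\pM$ within $D_s$. By Lemma \ref{lem:unique}, the new equivalence agrees with the old one in $D_s$ near $x_0$.

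Lemma \ref{lem:unique} also shows that these germs are compatible with one another. They define an equivalence near the compact set $\{\rho\le s\}$.

Suppose that $\Phi(x)=\Phi(x')$ for two distinct points of this set. Both are interior points. The parts of $D_s$ near $x$ and near $x'$ have disjoint images. So both points lie on $\{\rho=s\}$, and the two image hypersurfaces are tangent. A null geodesic tangent to them enters both images, by strict null-convexity. This is a contradiction. Thus $\Phi$ is injective on $\{\rho\le s\}$, and hence on $D_{s'}$ for some $s'>s$. This contradicts the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:local} and \ref{thm:global}]
On the side of $U$, apply Proposition \ref{prop:hyp}(a), Theorem \ref{thm:core} and Proposition \ref{prop:global} to $P_j=\Box_{g_j,A_j,q_j}$. Lemma \ref{lem:translate} gives \eqref{eq:gauge}. Since $\mu=1$ on the boundary, $\omega=1$ there and $\varphi$ is locally constant there.

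On the side of $V$, reverse time and use the transposes $P_j^t=\Box_{g_j,-A_j,q_j}$. Let $\Lambda_j'$ be their DN maps from $V$ to $U$. Let $\kappa>0$ be a smooth function on $M$ that equals the ratio $dS_{g_2}/dS_{g_1}$ of the boundary volume densities on $\pM$. Green's formula and \eqref{eq:data} give $\Lambda_1'(\kappa h)=\kappa\Lambda_2'h$. Thus $P_1^t$ and $\kappa P_2^t\kappa^{-1}$ have the same DN map from $V$ to $U$, and the preceding results apply to them.

We obtain \eqref{eq:equiv} for $P_1^t$ and $P_2^t$, with $\Phi=\mathrm{id}$ and $\mu=\kappa=e^{(n-1)\varphi}$ on the boundary. By Lemma \ref{lem:translate}, $\omega=1$ on the boundary and $e^{n\varphi/2}$ is locally constant there. Replacing $\omega$ by $\omega^{-1}$ gives \eqref{eq:gauge}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hemi}]
Consider a light ray through a point with $x_{n-1}>0$. Its spatial projection lies in a plane through the origin that is not contained in $\{x_{n-1}=0\}$. The lower hemisphere meets this plane in an open half-circle. A gliding ray traverses the whole circle. The reflection points of a broken ray advance by a fixed angle in $(0,\pi]$. If the angle is less than $\pi$, they cannot skip the half-circle. If it equals $\pi$, the ray runs along a diameter with one end in the half-circle. So all points with $x_{n-1}>0$ are $V$-visible.

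For $0<\epsilon\le1/10$, let $\rho=\epsilon(1-|x|^2+t^2/2)-x_{n-1}$. On $\{\rho<0\}$ we have $x_{n-1}>0$ and $|\nabla_x\rho|\ge1-2\epsilon>\sqrt{2\epsilon}\ge|\partial_t\rho|$. Also $\Hess\rho(X,X)=-\epsilon$ for null vectors $X$ with $dt(X)=1$. These sets are therefore foliated from $U$, and they exhaust $\{x_{n-1}>0\}$ as $\epsilon\to0$.

Apply Theorem \ref{thm:global}. By Lemma \ref{lem:unique}, $\Phi=\mathrm{id}$, and so $\varphi=0$. The lower half is treated in the same way from $V$. By continuity, $q_1=q_2$ on $M$, and $A_2-A_1$ is closed with zero pullback to $\pM$. Since $M$ is simply connected and $\pM$ is connected, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:window}]
If $g_1$ is close to $g_0$ in $C^1$ on the later slab, no null geodesic remains in the interior for all $T'<t<T'+3$. By (R1), every point with $t<T'$ is $V$-visible.

Choose $a\in\R^{n-1}$ with $|a|=T/\sqrt2-1>1$, and let $\rho=t^2/2-|x-a|^2$. Then
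\[
\{|t|<T-2\sqrt2\}\subset\{\rho<0\}\subset\{|t|<T\}.
\]
On the compact set $\{\rho\le0\}$, the covector $d\rho$ is spacelike for $g_0$, and $\Hess\rho$ is negative on null vectors. Both properties persist under small $C^1$ perturbations of the metric, so Theorem \ref{thm:global} applies.
\end{proof}

\end{document}
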